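# Fixed points of nilpotent groups of homeomorphisms of the sphere, the plane and the disc

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Franks, Handel and Parwani [FHP] proved that an abelian group of orientation-preserving $C^1$ diffeomorphisms of $S^2$ has an orbit with at most two points. They also proved that a finitely generated abelian subgroup of $\mathrm{Diff}^1_+(\mathbb R^2)$ with a compact invariant set has a global fixed point. Ribón [R1] extended both theorems to nilpotent groups. Firmo, Le Calvez and Ribón [FLR] removed finite generation from the plane theorem, and Ribón [R2] treated surfaces of negative Euler characteristic.

All these results assume $C^1$ regularity. Druck, Fang and Firmo [DFF] had already asked about nilpotent groups of homeomorphisms. The results known to me for homeomorphisms need extra hypotheses, such as finite fixed point sets [Ha] or generators that are Lipschitz-close to the identity [FRV]. We remove the regularity hypothesis entirely.

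**Theorem A.** *Every locally nilpotent group of orientation-preserving homeomorphisms of $S^2$ has an orbit with at most two points.*

**Theorem B.** *Every nilpotent group of orientation-preserving homeomorphisms of $\mathbb R^2$ that preserves a non-empty compact set has a global fixed point.*

**Theorem C.** *Every locally nilpotent group of homeomorphisms of the closed disc, orientation-preserving or not, has a global fixed point. In particular, commuting homeomorphisms of the disc have a common fixed point.*

To my knowledge these statements are new even for two commuting homeomorphisms.

**Method.** In [FHP, R1], smoothness ensures that a map is isotopically trivial near the accumulation points of its fixed set, which yields a Thurston normal form. This fails for homeomorphisms. Our main new step, Proposition 5.2, obtains a normal form relative to a minimal Cantor set from recurrence instead. A descent through universal covers (§6) then shows that one minimal set at a time suffices. Both steps rest on Le Calvez's linking theorem [LC]. The use of lifts with compact fixed sets, and the treatment of finite type pieces, come from [Ha, FHP, R1].

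## 2. Conventions and quoted results

Until §9 all homeomorphisms preserve orientation. We write $S^2=\mathbb R^2\cup\{\infty\}$. Actions need not be faithful, discs are closed, and minimal sets are compact and non-empty.

A *disc system* for a compact set $X$ is a finite family of disjoint discs, each meeting $X$, whose interiors cover $X$. It *separates* points that lie in different discs. A *transversal* consists of one point of $X$ from each disc. If $X$ is totally disconnected, it has disc systems with arbitrarily small discs.

The universal cover of a proper connected open subset of $S^2$ is a plane, and no non-trivial deck transformation preserves a non-empty compact set. So if every element of a group has a lift preserving one such set, these lifts form an action.

We use the following facts about a nilpotent group. Its subgroups are subnormal, its torsion elements form a subgroup, and its non-trivial normal subgroups meet the centre non-trivially. If it is finitely generated, then so are its subgroups, it is supersolvable and virtually torsion-free, and it either maps onto $\mathbb Z^2$ or is cyclic modulo its finite torsion subgroup.

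**(F1)** A homeomorphism of the plane with a non-empty compact invariant set has a fixed point (Brouwer). Finite order homeomorphisms of the plane, sphere or disc are conjugate to orthogonal maps (Kerékjártó).

**(F2)** A homeomorphism of $S^2$ fixing a closed set pointwise preserves each complementary component and acts trivially on its homology. This follows from naturality of Alexander duality.

**(F3)** [LC] If a homeomorphism of $\mathbb R^2$ has a periodic orbit of period at least $2$, then it has a fixed point $z$ such that the rotation number of the orbit in $\mathbb R^2\setminus\{z\}$ is non-zero in $\mathbb R/\mathbb Z$.

**(F4)** (Nielsen–Thurston theory; see [BLM, FM, I].) For finite $E\subset S^2$, the pure mapping class group $\mathrm{PMod}(E)$ of $(S^2,E)$ is torsion-free. An element preserving a multicurve fixes each of its curves. On each piece cut out by its canonical reducing curves, an element is the identity or pseudo-Anosov (pA). Nilpotent subgroups are abelian, and are infinite cyclic if they contain a pA element. For commuting elements, canonical reducing curves are equal or disjoint up to isotopy, and so are pA pieces.

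**(F5)** If $\varphi$ is pA, some power of $\varphi$ moves every vertex of the arc and curve graph a distance at least $3$ [MM]. If $t=\prod T_{c_j}^{k_j}$ is a multitwist, then for all simple closed curves $a,b$ [I, Lemma 4.2],
$$i(t(a),b)+i(a,b)\ \ge\ \sum_j(|k_j|-2)\,i(a,c_j)\,i(c_j,b).$$

**(F6)** [FHP, Lemma 2.12] Suppose a homeomorphism of a hyperbolic surface, possibly of infinite type, preserves the homotopy class of each of finitely many closed geodesics. Then it is isotopic to one that preserves the compact subsurface they fill and has finite order on it.

**(F7)** ([FHP, Proposition 4.2], [R1, Lemma 2.1 and Proposition 2.3].) Let a nilpotent group $G$ act on $S^2$ by homeomorphisms. Suppose it preserves a compact totally disconnected set $X$ and, up to isotopy rel $X$, a disc system for $X$ with at least three discs. Collapse the discs to marked points, and suppose the resulting group of mapping classes preserves no non-empty essential non-peripheral multicurve.

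Then this group is realised by an isomorphic, virtually cyclic group $\Theta$ of homeomorphisms. Each $a\in G$ is isotopic rel $X$ to a map $\hat a$ that permutes the discs and induces the corresponding element of $\Theta$.

Suppose the image of $G'\le G$ in $\Theta$ fixes an unmarked point $p$. Choose $\tilde p$ over $p$ in the universal cover of $S^2\setminus X$. For $a\in G'$, lift the isotopy from $\hat a$ to $a$, starting at the lift that fixes $\tilde p$. This gives an action $a\mapsto\tilde a$ of $G'$, and $\operatorname{Fix}(\tilde a)$ is non-empty and compact whenever $a$ is non-trivial in $\Theta$.

In (F7), $G$ need not be finitely generated, since its image is [BLM]. Note also that $\Theta$ is cyclic or has a non-trivial central element of finite order.

## 3. Linking

Let $G$ act on the plane. A minimal set $K$ with more than one point is a *cyclic minimal set with generator* $f$ if $G=\langle H,f\rangle$, where $H$ is the kernel of the action on $K$. Then $f$ has no fixed point in $K$.

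Given a homeomorphism $f$, choose an isotopy $(f_t)$ from the identity to $f$. For $x\ne y$, let $w(x,y)$ be the variation of $\arg(f_tx-f_ty)$, measured in turns. Put $w_j(x,y)=\sum_{0\le i<j}w(f^ix,f^iy)$.

Call $z\in\operatorname{Fix}(f)$ *unlinked* with $K$ if some lift of $f$ to the universal cover of $\mathbb R^2\setminus\{z\}$ preserves a non-empty compact set lying over $K$. Otherwise call it *linked*. The lifts add $w(\cdot,z)-k$ to the angular coordinate, with $k\in\mathbb Z$. Hence $z$ is unlinked exactly when
$$w_j(x,z)=kj+O(1)\quad\text{for some }x\in K,\ k\in\mathbb Z.\tag{1}$$
In that case a minimal set of the lift over $K$ is disjoint from its deck translates, so it projects homeomorphically onto $K$. Thus, for a continuous function $u$ on $K$,
$$w(x,z)=k+u(fx)-u(x).\tag{2}$$

**Lemma 3.1.** *Let $K$ be a cyclic minimal set for $G$ with generator $f$.*

*(a) If $D_1,D_2$ are discs with $K\subset D_1$ and $D_1\cup f(D_1)\subset D_2$, then fixed points of $f$ outside $D_2$ are unlinked.*

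*(b) Let $(f_t)$ be an isotopy rel $K$ with $f_0=f$, lifted to the universal cover of a component $U$ of $\mathbb R^2\setminus K$. Suppose $\tilde f_i$ fixes a point over $z_i$ for $i=0,1$. Then $z_0$ is linked for $f_0$ if and only if $z_1$ is linked for $f_1$.*

*(c) The linked fixed points of $f$ form a non-empty compact set.*

*(d) If $G$ is nilpotent and $z\in\operatorname{Fix}(G)$ is unlinked, then a single non-empty compact set over $K$ is preserved by a lift of each element of $G$. So linking of global fixed points does not depend on the generator.*

*(e) Let $f$ also act on a simply connected surface $Y$ with a non-empty compact invariant set $C$. If an equivariant continuous map $Y\to\mathbb R^2\setminus\{z\}$ sends $C$ into $K$, then $z$ is unlinked. In particular, being unlinked passes to quotient planes obtained by equivariantly collapsing continua that miss $z$.*

*Proof.* (a) Lift $D_2$ homeomorphically. Some lift of $f$ preserves the resulting copy of $K$.

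(b) Let $\alpha$ be the projection of a path joining the two fixed points, and let $v(x)$ be the variation of $\arg(x-\alpha(s))$. The path $f_0(\alpha)$ followed by $t\mapsto f_t(z_1)$ is homotopic to $\alpha$ in $U$. So, with the concatenated isotopy for $f_1$,
$$w^{f_1}(x,z_1)=w^{f_0}(x,z_0)+v(fx)-v(x)\qquad(x\in K).$$
Now use (1).

(c) By (b), linking is locally constant on $\operatorname{Fix}(f)$. With (a) this gives compactness.

Suppose every fixed point is unlinked. Take discs as in (a) with $K\subset\operatorname{int}D_1$. By the formula in (b) and compactness, the functions $u$ in (2) can be chosen equicontinuous as $z$ ranges over $\operatorname{Fix}(f)\cap D_2$.

Take $x\in K$ and a small round disc $\Delta\subset D_1$ centred at $x$ with $f(\Delta)\cap\Delta=\emptyset$. Let $f^rx$ be the first return of $x$ to $\operatorname{int}\Delta$. Choose $p$ supported in $\Delta$ with $p(f^rx)=x$. Then $pf$ has the same fixed points as $f$, and $x$ has period $r\ge2$ for $pf$.

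If $\Delta$ is small enough, (2) shows that the total winding of this orbit about any fixed $z\in D_2$ is within $1/2$ of $rk$, where $k=k(z)$. Being an integer, it equals $rk$. For fixed $z\notin D_2$ the rotation number is an integer by (a) applied to $pf$. This contradicts (F3).

(d) Identify the preimage of $K$ with $K\times\mathbb Z$ so that a lift of $f$ acts by $(x,i)\mapsto(fx,i)$. A lift of $a\in H$ acts by $(x,i)\mapsto(x,i+\ell(x))$ with $\ell$ continuous. Taking the commutator with the lift of $f$ replaces $\ell$ by $\ell\circ f-\ell$. The group of all lifts is a central extension of a nilpotent group, so it is nilpotent. Hence $j\mapsto\ell(f^jx)$ is a bounded polynomial, and $\ell$ is constant by minimality. So some lift of $a$ preserves $K\times\{0\}$.

(e) Lift the map to the universal cover and take the image of $C$. ∎

## 4. Pseudo-Anosov pieces relative to finite subsets

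In this section $X\subset S^2$ is compact and totally disconnected, with $\infty$ as an isolated point. We are given a finitely generated nilpotent group $G=\langle H,f\rangle$ and a homomorphism from $G$ to the mapping class group of $(S^2,X)$. We assume that:

- $G$ fixes $\infty$;
- $H$ is normal and fixes $X$ pointwise;
- $X$ is a finite union of minimal sets.

Thus $X$ carries an invariant probability measure $\mu$ of full support. For each finite $E\subset X$, the group $H$ has an abelian image in $\mathrm{PMod}(E)$.

A *pA set* is a finite $F\subset X$ such that some element of $H$ is pA on $S^2\setminus F$. It has at least four points. A *pA system* on a finite $E\subset X$ is a disc system for $E$ that is $H$-invariant up to isotopy rel $E$ and whose transversals are pA sets. The last condition does not depend on the transversal, since it concerns the action on the sphere with the discs collapsed.

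A pA system on $E$ is also one on any subset meeting every disc. Since $H$ is normal, $G$ carries pA systems to pA systems.

**Lemma 4.1.** *(a) Two pA systems on $E$ that both separate three given points are isotopic rel $E$.*

*(b) If $F\subset E$ is a pA set, some pA system on $E$ separates the points of $F$. Call it $\mathcal D(E,F)$.*

*(c) Let $F\subset E\subset E'$. Then $\mathcal D(E',F')=\mathcal D(E',F)$ for every transversal $F'$ of $\mathcal D(E,F)$. In particular, points separated by $\mathcal D(E,F)$ are separated by $\mathcal D(E',F)$.*

*Proof.* (a) The complement of a pA system is a pA piece of an element of $H$. By (F4), two such pieces are isotopic or disjoint. If they are disjoint, the first lies in a disc $D$ of the second system. Then all points outside $D$ lie in one disc of the first system, so the two systems cannot separate the same three points.

(b) Let $g\in H$ be pA rel $F$. Each canonical reducing curve of $g$ rel $E$ has at most one point of $F$ on one of its sides. Orient the edges of the dual tree away from these sides and take a sink. Each complementary disc of the corresponding piece contains at most one point of $F$.

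If $g$ were the identity on this piece, it would be trivial rel $F$. So it is pA there. The complementary discs, together with small discs about the punctures of the piece, form the required system. It is $H$-invariant because $H$ commutes with $g$ rel $E$.

(c) Some transversal contains $F$. Any two transversals are joined by a chain in which one point changes at a time, and consecutive ones share at least three points. Apply (a). ∎

**Lemma 4.2.** *A pA system on $E$ is a pA system on every finite $E'\subset X$ sufficiently close to $E$ in the Hausdorff metric.*

*Proof.* Let $\Sigma$ be the compact surface outside the discs. For each of finitely many generators $s$ of $H$, the embedding $s|_\Sigma$ is isotopic in $S^2\setminus E$ to a self-homeomorphism of $\Sigma$. These isotopies have compact image, so they miss $E'$ if $E'$ is close to $E$. Thus $H$ preserves the system rel $E'$ and acts on $\Sigma$ as before. ∎

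Call a clopen subset of $X$ *periodic* if a non-zero power of $f$ preserves it. The *fibre* of $x\in X$ is the intersection of all periodic clopen sets containing $x$.

**Lemma 4.3.** *No pA system separates two points of the same fibre.*

*Proof.* By Lemma 4.2, the ordered pA sets with $m$ points form an open invariant set $\Omega\subset X^m$. For $F=(y_1,\dots,y_m)\in\Omega$, put
$$P(F)=\{x\in X:\ \mathcal D(F\cup\{x\},F)\text{ does not separate }x\text{ from }y_1\}.$$
By Lemmas 4.1(a) and 4.2, the truth of $x\in P(F)$ is locally constant on $\Omega\times X$. Since $X$ is compact, $P(F)$ is clopen and locally constant in $F$. Also $P(fF)=fP(F)$.

Take a neighbourhood of $F$ on which $P$ is constant. By Poincaré recurrence for $\mu^m$, it meets its image under some $f^r$ with $r\geq1$. Hence $P(F)$ is periodic.

If a pA system separates $x$ and $x'$, take a transversal $F=(x,x',\dots)$. Then $P(F)$ contains $x$ but not $x'$. ∎

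Let $U_0\ni\infty$ be a finite set of $G$-fixed points of $X$. Let $U_1,\dots,U_m$ be disjoint non-empty periodic clopen sets missing $U_0$. A set is *admissible* if it consists of $U_0$ and between one and three points of each other $U_i$.

We call $B=(U_0;U_1,\dots,U_m)$ a *box* if each admissible $E$ has a pA system $\mathcal D(E)=\{D_0,\dots,D_m\}$ with $D_i\cap E=U_i\cap E$. Let $G_B\supset H$ be the finite index subgroup preserving every $U_i$.

**Lemma 4.4.** *Given a pA system $\{D_0,\dots,D_m\}$ on $E$ with $\infty\in E\cap D_0$, there is a box with $U_0=\{\infty\}$ and $U_i\supset E\cap D_i$ for $i\ge1$.*

*Proof.* For $i\ge1$, let $\Phi_i$ be the union of the fibres that meet $E\cap D_i$. These compact sets are disjoint by Lemma 4.3.

Let $E'$ consist of $\infty$ and between one and three points of each $\Phi_i$. Let $F\subset E$ be a transversal. By Lemma 4.3, every disc of $\mathcal D(E\cup E',F)$ meets $E$, so this system is isotopic rel $E$ to the given one. Hence it is a pA system on $E'$ inducing the partition into $\{\infty\}$ and the sets $E'\cap\Phi_i$.

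By Lemma 4.2, the corresponding property holds on an open neighbourhood of $\prod\Phi_i^3$ in $X^{3m}$. By compactness, this neighbourhood contains $\prod U_i^3$ for suitable disjoint periodic clopen sets $U_i\supset\Phi_i$. ∎

Fix a box $B$. For $y,y'\in U_1\times\dots\times U_m$, move each $y_i$ to $y_i'$ inside the disc $D_i$ of $\mathcal D(y\cup y'\cup U_0)$, keeping $U_0$ still. By Lemma 4.1(a), this defines a homotopy class $\sigma(y,y')$ of paths of configurations in the plane. It has three properties:

- $\sigma(y,y')\sigma(y',y'')=\sigma(y,y'')$, as one sees in $\mathcal D(y\cup y'\cup y''\cup U_0)$;
- $a\sigma(y,y')=\sigma(ay,ay')$ for $a\in G_B$;
- if $y'$ is near $y$, then $\sigma(y,y')$ is the short straight path, by Lemma 4.2.

Fix $y$. For $a\in G_B$, let $\rho(a)$ be the mapping class of $a$ followed by the point push along $\sigma(ay,y)$. By the first two properties,
$$\rho:G_B\to\mathrm{PMod}(y\cup U_0)$$
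is a homomorphism. It extends the natural one on $H$. If $U_0=\{\infty\}$, its image is nilpotent and contains a pA element, so it is infinite cyclic.

**Lemma 4.5.** *Let the homeomorphism $h$ represent an element of $G_B$, and let $w_j$ be its winding functions. For $1\le i<l\le m$ there is an integer $k_{il}$ such that*
$$w_j(x,x')=k_{il}\,j+O(1)\qquad(x\in U_i,\ x'\in U_l).$$
*The same holds, with an integer slope, for $x\in U_i$ and $x'\in U_0\setminus\{\infty\}$. If $\rho(h)=1$, all the $k_{il}$ are equal.*

*Proof.* Fix two strands. Write $w(y)$ for their winding under $h$, and $v(y,y')$ for their winding along $\sigma(y,y')$. By the first and third properties, $v$ is a continuous, hence bounded, cocycle.

The number $k(y)=w(y)+v(hy,y)$ is the winding of a loop, so it is an integer. Applying the isotopy from the identity to $h$ to the path $\sigma(y,y')$ gives
$$w(y)+v(hy,hy')=v(y,y')+w(y').$$
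Hence $k(y)=k$ is constant, and summing gives $w_j(y)=kj-v(h^jy,y)$.

If $\rho(h)=1$, the pure braid formed by the isotopy and $\sigma(hy,y)$ is a power of the full twist. All its pairwise windings are then equal. ∎

## 5. Normal form at a minimal set

We prove the following two statements together by induction on $n$. In both, $G$ is a finitely generated nilpotent group of Hirsch length at most $n$ acting on the plane.

**P($n$).** If $G$ preserves a non-empty compact set, it has a global fixed point.

**C($n$).** Let $K$ be a cyclic minimal set with generator $f$. Then the action lifts to the universal cover of an invariant component of $\mathbb R^2\setminus K$ so that $\operatorname{Fix}(\tilde f)$ is non-empty, compact, and projects to points linked with $K$.

**Lemma 5.1.** *Assume P($n$), and let $G$ be as above.*

*(a) If some $a\in G$ has a non-empty compact fixed set, then so does $G$.*

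*(b) If C($n$) also holds and $K$ is a cyclic minimal set, then the set $Q(K)$ of global fixed points linked with $K$ is non-empty and compact.*

*Proof.* For (a), apply P($n$) successively along a subnormal series from $\langle a\rangle$ to $G$. Each group preserves the compact fixed set of the previous one. For (b), apply (a) to the lifted action and use Lemma 3.1(c). ∎

The statements are vacuous for $n=-1$. In this section and the next, fix $n\ge0$ and assume P($n-1$) and C($n-1$).

**Proposition 5.2.** *Let $G$ be as above, with a cyclic minimal Cantor set $K$. Let $H$ be the kernel of the action on $K$, and put $X=K\cup\{\infty\}$. Then one of the following holds:*

*(i) $H$ is trivial in $\mathrm{PMod}(E)$ for every finite $E\subset X$;*

*(ii) $K$ has a disc system in $\mathbb R^2$, with at least two discs, that is $G$-invariant up to isotopy rel $K$.*

*Proof.* **Step 1: pA pieces have bounded size.** Let $F\ni\infty$ be a pA set. For $x,x'\in X$, write $x\approx x'$ if no $\mathcal D(E,F)$ with $E\supset F\cup\{x,x'\}$ separates them. By Lemma 4.1(c), this is an equivalence relation, and it is unchanged if $F$ is replaced by a transversal of some $\mathcal D(E,F)$. We claim that it has finitely many classes. Suppose not.

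Lemma 4.4 gives a box $B_0$ around $F$. For $a\in G_{B_0}$, the sets $F$ and $aF$ are transversals of one pA system, so $a$ preserves $\approx$. The set $K$ is a finite union of clopen $G_{B_0}$-minimal sets. One of them, $M$, meets infinitely many classes. So does every non-empty open subset of $M$, because finitely many of its translates cover $M$. After replacing $F$, we may assume that $F=\{\infty,y_1,\dots,y_m\}$ with $y_1\in M$.

Take a box $B=(\{\infty\};U_1,\dots,U_m)$ with $y_i\in U_i$, and its homomorphism $\rho$ to $\mathrm{PMod}(F)$. Choose $g\in H$ that is pA rel $F$, and put $A=\ker\rho$.

The group $A$ has smaller Hirsch length than $G$, and $A\langle g\rangle$ has finite index in $G$. Hence $A=\langle A\cap H,h\rangle$, where $h$ acts on $K$ as a non-zero power of the generator. The $h$-minimal set $K_1$ containing $y_1$ is clopen in $K$ and lies in $U_1$. So it meets infinitely many classes.

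By Lemma 5.1(b) for $A$, the set $Q(K_1)\subset\operatorname{Fix}(A)$ is non-empty and compact. It misses $K$. It is $g$-invariant by Lemma 3.1(d), since $g$ normalises $A$ and preserves $K_1$. Choose a $g$-recurrent point $z\in Q(K_1)$.

We now make $z$ a global fixed point at the level of mapping classes. Choose $N\geq1$ with $z'=g^Nz$ very close to $z$. Choose $p$ supported in a small disc about $z$ with $p(z')=z$.

Let $a$ belong to a fixed finite generating set of $A$. It fixes $z$ and $z'$. So $pap^{-1}a^{-1}$ fixes $z$ and is supported in a disc missing $X$, and is therefore isotopically trivial rel $X^+=X\cup\{z\}$. It follows that $pap^{-1}$ is isotopic to $a$ rel $X^+$ for all $a\in A$.

Hence $a\mapsto a$, $g^N\mapsto pg^N$ defines a homomorphism from $G^+=A\rtimes\langle g^N\rangle$ to the mapping class group of $(S^2,X^+)$. Forgetting $z$ recovers the original homomorphism. Section 4 applies to $G^+$, $H\cap G^+$ and $X^+$. Since $H\cap G^+$ has finite index in $H$, the pA sets and pA systems on subsets of $X$ are unchanged. There are two cases.

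*Case 1: some $\mathcal D(E,F)$, with $F\cup\{z\}\subset E\subset X^+$, separates $z$ from $\infty$.* Enlarge $E$ so that the system also separates three points of $K_1$. One of these, $x$, is separated from both $z$ and $\infty$.

Apply Lemma 4.4 to get a box $B'$. Base its homomorphism $\rho'$ at a transversal containing $F$. Forgetting the points outside $F$ sends $\rho'$ to $\rho$, since by Lemma 4.1(a) it sends the paths $\sigma$ for $B'$ to those for $B$.

The image of $\rho'$ is infinite cyclic, $\rho(g^N)\ne1$, and $\mathrm{PMod}(F)$ is torsion-free. So forgetting is injective on the image of $\rho'$. Choose $r\ge1$ with $h^r\in G^+_{B'}$. Since $\rho(h^r)=1$, we get $\rho'(h^r)=1$.

Let $w_j$ be the winding functions of $h$. Lemma 4.5 for $B'$ shows that $w_{rj}(x,z)-w_{rj}(y_1,y_2)$ is bounded. Lemma 4.5 for $B$ gives $w_j(y_1,y_2)=kj+O(1)$ with $k\in\mathbb Z$. Since $w(\cdot,z)$ is bounded on $K_1$, we obtain $w_j(x,z)=kj+O(1)$. By (1), this contradicts $z\in Q(K_1)$.

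*Case 2: no such system separates $z$ from $\infty$.* We show that $(\{\infty,z\};U_1,\dots,U_m)$ is a box. Let $E$ be admissible for $B$, and let $F'$ be a transversal of $\mathcal D(E)$. The sets $F$ and $F'$ are transversals of one pA system. So, by Lemma 4.1(c), $\mathcal D(E\cup\{z\},F')$ does not separate $z$ from $\infty$. It is therefore a pA system on $E$, isotopic rel $E$ to $\mathcal D(E)$, as required.

Lemma 4.5 now gives $w_j(y_1,z)=kj+O(1)$ with $k\in\mathbb Z$. This is the same contradiction, and the claim follows.

**Step 2: a reducing curve persists.** Call a simple closed curve in $\mathbb R^2\setminus K$ *persistent* if, for some $g\in H$, it is a canonical reducing curve of $g$ rel every finite $E\subset X$ containing a certain finite set. We show that if (i) fails, a persistent curve exists.

We use the following construction, given $g\in H$, $N\ge1$ and a finite set $F$ with $\infty\in F\subset X$. Choose a disc system $\mathcal S'$ for $K$ in the plane, each disc containing at most one point of $F$. Since $g^N$ fixes $K$ pointwise, there is a finer system $\mathcal S$ such that each $D\in\mathcal S$ satisfies
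$$D\cup g^N(D)\subset\operatorname{int}D'\quad\text{for some }D'\in\mathcal S'.\tag{3}$$
Let $W$ be the complement in $\mathbb R^2$ of the discs of $\mathcal S$. Call a finite $E\subset X$ *large* if it contains $F$ and at least two points of each $D\in\mathcal S$. Curves in $W$ that are isotopic rel a large $E$ are isotopic in $W$.

*Suppose a pA set exists.* By Lemma 4.1(b) there is one containing $\infty$. By Step 1 we can choose a pA set $F\ni\infty$ with one point in each class. Then $F$ is a transversal of every $\mathcal D(E,F)$.

Let $g\in H$ induce a pA class $\varphi$ rel $F$, and let $\varphi^N$ be the power given by (F5). For large $E$, let $\Sigma_E$ be the complement of $\mathcal D(E,F)$. The action of $g$ on $\Sigma_E$ is conjugate to $\varphi$.

The surface $\Sigma_E$ cannot be isotoped into a disc $D'\in\mathcal S'$, since at least two points of $F$ lie outside $D'$. Suppose some $\partial D$, with $D\in\mathcal S$, meets $\Sigma_E$ essentially. Then so does the curve $\partial D'$ in (3), for otherwise $\Sigma_E$ could be isotoped off $D'$.

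The curve $\partial D'$ is disjoint from $\partial D$ and $g^N(\partial D)$. Take geodesic representatives rel $E$ and intersect them with $\Sigma_E$. We obtain a vertex of the arc and curve graph of $\Sigma_E$ that $\varphi^N$ moves by at most $2$, a contradiction.

So $\Sigma_E$ can be isotoped into $W$. For large $E\subset E'$, the system $\mathcal D(E',F)$ is isotopic to $\mathcal D(E,F)$ rel $E$. Thus the boundary curves of $\Sigma_E$, as curves in $W$, do not depend on $E$. The boundary of any disc of the system not containing $\infty$ is persistent.

*Suppose no pA set exists.* Then every element of $H$ is a multitwist rel every finite set. Choose $g\in H$ that is non-trivial rel some $F\ni\infty$, and take $N=3$.

For large $E$, let $\mathcal T_E$ be the set of twist curves of $g$ rel $E$ that have at least two points of $F$ on each side. It is non-empty because $g\ne1$ rel $F$.

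Let $c\in\mathcal T_E$. Apply (F5) to $g^3$ and the curves $\partial D,\partial D'$ in (3). The left side vanishes, so $i(c,\partial D)\,i(c,\partial D')=0$. Since $c$ cannot be isotoped into $D'$, it can be isotoped off $D$. This holds for every $D$, so $c$ can be isotoped into $W$.

For large $E\subset E'$, the multitwist rel $E$ is obtained from the one rel $E'$ by forgetting points. The curves of $\mathcal T_{E'}$ lie in $W$, so they remain distinct rel $E$, and no other twist curve becomes isotopic to one of them. Hence $\mathcal T_E=\mathcal T_{E'}$ as sets of curves in $W$, and these curves are persistent.

**Step 3: persistent curves have finite orbits.** The group $G$ permutes the isotopy classes of persistent curves. By (F4), any two are disjoint up to isotopy rel every sufficiently big finite set. Take such a set containing a transversal of a disc system that misses both curves. It follows that they are disjoint up to isotopy rel $K$.

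A persistent curve surrounds a non-empty proper clopen subset of $K$. All curves in its orbit surround sets of the same positive $\mu$-measure. If two of them are nested, the annulus between them misses $K$, so they are isotopic. Distinct curves in the orbit therefore surround disjoint sets.

So the orbit is finite and bounds disjoint discs. By minimality these discs cover $K$, and there are at least two. This is (ii). ∎

**Proposition 5.3.** *C($n$) holds.*

*Proof.* By Lemma 3.1(c), $f$ has a linked fixed point $z$. Let $U$ be the unbounded component of $\mathbb R^2\setminus K$. By minimality, $K=\partial U$, so the bounded components are simply connected.

Suppose $z$ lies in a bounded component $V$. Then $V$ is $G$-invariant by (F2). The set $\operatorname{Fix}(f)\cap V$ is compact, and consists of linked points by Lemma 3.1(b). So we are done.

Now suppose $z\in U$. Then $\mathbb R^2\setminus U$ is disconnected. Otherwise it would be a non-separating continuum missing $z$, some lift of $f$ would preserve a homeomorphic lift of it, and $z$ would be unlinked.

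Collapse each component of $\mathbb R^2\setminus U$ to a point. By Moore's theorem the quotient is a plane, and $K$ maps onto a totally disconnected cyclic minimal set with complement $U$. By Lemma 3.1(e), it suffices to treat that set. So assume that $K$ is finite or a Cantor set.

*Case 1: $K$ has a disc system in the plane with $q\ge2$ discs that is invariant up to isotopy.* This includes the case of finite $K$. Take $q$ minimal and add a disc about $\infty$.

The group $G$ permutes the $q$ discs transitively. The orbit of a curve in an invariant multicurve on the collapsed sphere would bound a system with fewer discs, but still at least two. So (F7) applies. The $q$ marked points in the plane form a cyclic minimal set $O$ for $\Theta$.

We claim that $\Theta$ fixes a point $p\in\mathbb R^2$ linked with $O$. If $\Theta$ is cyclic, use Lemma 3.1(c),(d). Otherwise $\Theta$ has a central element conjugate to a non-trivial rotation. Its centre $p$ is fixed by $\Theta$. No lift of this rotation to the universal cover of $\mathbb R^2\setminus\{p\}$ has a bounded orbit, so $p$ is linked by Lemma 3.1(d).

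Now (F7) gives a lifted action with $\operatorname{Fix}(\tilde f)$ non-empty and compact. By Lemma 3.1(e), $p$ is linked with $K$ for $\hat f$. By Lemma 3.1(b), $\operatorname{Fix}(\tilde f)$ projects to linked points.

*Case 2: there is no such system.* Then $K$ is a Cantor set, $G=H\rtimes\langle f\rangle$, and Proposition 5.2(i) holds.

Each $a\in H$ induces an inner automorphism $a_*$ of the free group $\pi_1U$. To see this, exhaust $U$ by complements $W_j$ of disc systems with at least two discs. For each $j$, some $\pi_1W_l$ contains both $\pi_1W_j$ and $a_*\pi_1W_j$. It maps isomorphically onto $\pi_1(\mathbb R^2\setminus E)$, where $E$ is a transversal. So $a_*$ agrees on $\pi_1W_j$ with a conjugation. The conjugating element is unique because $\pi_1W_j$ is non-abelian, and hence it is independent of $j$.

Thus each $a\in H$ has a unique lift to $\tilde U$ commuting with the deck group. Take a linked fixed point $z$ of $f$, and a lift $\tilde f$ fixing a point over $z$. Together these lifts define an action of $G$.

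The set $\operatorname{Fix}(\tilde f)$ projects by a local homeomorphism onto a clopen subset of $\operatorname{Fix}(f)$. This subset consists of linked points by Lemma 3.1(b), so it is compact. It remains to show that the projection is injective. If it is not, $\tilde f$ commutes with a deck transformation $T\neq1$.

Suppose $T$ is not peripheral at $\infty$. By (F6), $f$ preserves up to isotopy the subsurface filled by the closed geodesic of $T$. The bounded complementary discs of this subsurface cover $K$ by minimality. There are at least two, since $T$ is not peripheral. They are also $H$-invariant up to isotopy, contrary to the hypothesis of Case 2.

Suppose $T$ is peripheral at $\infty$. Isotope $f$ rel $K$ to be the identity on an annular neighbourhood of $\infty$. The corresponding lift commutes with $T$, so it preserves the lift of this annulus stabilised by $T$. After a further isotopy by full turns near $\infty$, it fixes points lying over points arbitrarily far away. By Lemma 3.1(a),(b), $z$ is then unlinked, a contradiction. ∎

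## 6. Proof of P($n$)

We may assume that the action is faithful. If $G$ has torsion, it has a non-trivial central element of finite order, whose unique fixed point is global. If $G$ is cyclic, use (F1).

Otherwise $G$ maps onto $\mathbb Z^2$. Let $H_1,H_2$ be the kernels of the two coordinates. They have smaller Hirsch length, and $G=H_1H_2$. Choose $f\in H_2$ with $G=\langle H_1,f\rangle$. Suppose that $G$ has no global fixed point. Then no lifted action has one either.

**Step 1: $\operatorname{Fix}(H_1)$ contains a non-empty compact $G$-invariant set.** Take a series $1=G_0\subset\dots\subset G_r=H_1$ of normal subgroups of $G$ with cyclic quotients. Given a non-empty compact invariant set $C\subset\operatorname{Fix}(G_j)$, we find one in $\operatorname{Fix}(G_{j+1})$.

If $C$ meets $\operatorname{Fix}(G_{j+1})$, take the intersection. Otherwise every $G_{j+1}$-minimal set $M\subset C$ is a cyclic minimal set for $G_{j+1}$, and they have a common generator. The union of the sets $Q(M)\subset\operatorname{Fix}(G_{j+1})$ is non-empty by Lemma 5.1(b). It is bounded and $G$-invariant by Lemma 3.1(a),(d). Take its closure.

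**Step 2: a tower of planes.** Apply C($n$) to a minimal set in $\operatorname{Fix}(H_1)$. We get an action on a plane $Y_0$ in which $N_0=\operatorname{Fix}(H_2)$ is non-empty and compact, by Lemma 5.1(a).

Suppose we have an action on a plane $Y_i$ in which $N_i=\operatorname{Fix}(H_2)$ is non-empty and compact. Choose a $G$-minimal set $L\subset N_i$. It is a cyclic minimal set for $H_1$. So $Q(L)\subset\operatorname{Fix}(H_1)$ is non-empty, compact and $G$-invariant.

Choose a $G$-minimal set $K_i\subset Q(L)$. By C($n$), the action lifts to the universal cover $Y_{i+1}$ of a component of $Y_i\setminus K_i$, with $\operatorname{Fix}(\tilde f)$ non-empty and compact. The fixed set $N_{i+1}$ of $H_2$ in $Y_{i+1}$ is again non-empty and compact.

*The projection $N_{i+1}\to N_i$ is injective.* A deck transformation carrying one fixed point of $\tilde f$ to another commutes with $\tilde f$. It therefore preserves the compact set $\operatorname{Fix}(\tilde f)$, and is trivial.

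*Its image misses $L$.* Otherwise the part of $N_{i+1}$ over $L$ is a non-empty compact invariant set. For $x\in K_i$, apply Lemma 3.1(e) to the projection $Y_{i+1}\to Y_i\setminus\{x\}$. It shows that $x$ is unlinked with $L$, contradicting $K_i\subset Q(L)$.

Hence the images $\bar N_i\subset N_0$ of the sets $N_i$ form an infinite strictly decreasing sequence.

**Step 3: only finitely many images are possible.** In $Y_0$, the closed set $Z=\operatorname{Fix}(H_1)$ misses the compact set $N_0$. Choose $\delta>0$ with the following property. If $z,z'\in N_0$ and $|z-z'|<\delta$, then the segment $[z,z']$ and its images under a fixed finite generating set of $H_2$ lie in a ball missing $Z$.

Suppose such a $z$ is the image of $\tilde z\in N_i$. Every $K_j$ projects into $Z$, so the ball lifts through each stage of the tower to a ball containing $\tilde z$. Each generator of $H_2$ fixes $\tilde z$, so it carries the lifted segment into this lifted ball. It therefore fixes the point of the lifted ball over $z'$. Hence $z'\in\bar N_i$.

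So each $\bar N_i$ is a union of $\delta$-chain components of $N_0$. There are finitely many such components, which contradicts Step 2. ∎

The induction is complete. Thus Theorem B and Lemma 5.1 hold for all finitely generated nilpotent groups. By the finite intersection property, Lemma 5.1 then holds for all nilpotent groups.

## 7. Proof of Theorem B

Let $G$ be nilpotent with a minimal set $K$, which we may assume is not a point. Let $H$ be the kernel of the action on $K$. Choose $f\notin H$ that is central modulo $H$. Then $A=\langle H,f\rangle$ is normal, so $f$ has no fixed point in $K$. Each $f$-minimal subset of $K$ is a cyclic minimal set for $A$.

For $z\in\operatorname{Fix}(A)$, let $\ell(z)$ be the family of $f$-minimal subsets of $K$ linked with $z$. By Lemma 3.1(a),(b), $\ell$ is locally constant and is empty outside a disc. So it takes finitely many values. It is $G$-equivariant by Lemma 3.1(d), and some value $\mathcal L$ is non-empty by Lemma 5.1(b).

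The compact set $Q=\ell^{-1}(\mathcal L)$ is therefore invariant under a finite index subgroup $G_1\supset A$. Choose discs with $K\cup Q\subset\operatorname{int}D_1$ and $D_1\cup f(D_1)\subset D_2$.

**Claim.** *Every finitely generated $G'\le G_1$ containing $f$ has a fixed point in $D_2$.*

Suppose not. Let $U$ be the component of $\mathbb R^2\setminus\operatorname{Fix}(G')$ containing $D_2$. It is $G'$-invariant by (F2). Call the lifts of $D_2$ to $\tilde U$ *sheets*.

For $\tilde z$ over $Q$, lift $A'=A\cap G'$ so that it fixes $\tilde z$. Call this the lift *at* $\tilde z$. For $M\in\mathcal L$, let $M_{\tilde z}$ be the copy of $M$ in the sheet of $\tilde z$. We first show:

$(*)$ *For the lift at $\tilde z$, the only $\tilde f$-minimal set over $M$ that is linked with $\tilde z$ is $M_{\tilde z}$.*

The map $\tilde f$ sends $TM_{\tilde z}$ to $f_*(T)M_{\tilde z}$, where $f_*$ is the induced automorphism of the free deck group. By (F2), $f_*$ is trivial on the abelianisation, hence on all the torsion-free lower central quotients.

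It follows that every periodic point of $f_*$ is fixed. Indeed, if $f_*(T)T^{-1}\ne1$, it has a non-zero leading term $\xi$ in some lower central quotient, and $f_*^j(T)T^{-1}$ has leading term $j\xi$.

So the minimal sets over $M$ are the sets $TM_{\tilde z}$ with $f_*(T)=T$. For $T\neq1$ these are unlinked with $\tilde z$, by Lemma 3.1(a). The set $M_{\tilde z}$ is linked with $\tilde z$, because this is determined by the embedding $f:D_1\to D_2$. This proves $(*)$.

Now let $f\in J\le A'$, and suppose the lift of $J$ at $\tilde z$ preserves $M_{\tilde z}$. Let $b\in G'$ normalise $J$, and let $\tilde b$ be any lift. Then $\tilde bM_{\tilde z}$ is invariant under the lift of $J$ at $\tilde b\tilde z$, and it projects homeomorphically onto $bM$. By Lemma 3.1(d), it is linked with $\tilde b\tilde z$. By $(*)$,
$$\tilde bM_{\tilde z}=(bM)_{\tilde b\tilde z}.\tag{4}$$

Apply (4) along a subnormal series from $\langle f\rangle$ to $A'$. We find that the lift of $A'$ at $\tilde z$ preserves $M_{\tilde z}$. Since $A'$ is normal in $G'$, (4) then holds for all $b\in G'$.

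Let $\tilde Q$ be the copy of $Q$ in one sheet. The set $M_{\tilde z}$ is the same for all $\tilde z\in\tilde Q$, so by (4) the set $\tilde b\tilde Q$ lies in a single sheet. Thus every $b\in G'$ has a lift preserving $\tilde Q$. By §6, $G'$ has a fixed point in $U$, which is absurd. This proves the Claim.

By compactness of $D_2$, the group $G_1$ has a fixed point, so $G$ has a finite orbit $O$. Suppose $|O|\ge2$. As in Case 1 of Proposition 5.3, take an invariant disc system for $O$ with the least number $q\ge2$ of discs, add a disc about $\infty$, and apply (F7).

The group $\Theta$ is cyclic or has non-trivial central torsion, so by (F1) it fixes a point of the plane. This point is unmarked. Then (F7) and Lemma 5.1(a) give a global fixed point of $G$. ∎

## 8. Proof of Theorem A

The next lemma is the argument of [FHP, Lemma 7.2].

**Lemma 8.1.** *Let a nilpotent group $G$ act on $S^2$, preserving a compact set $K$. Suppose it preserves the homotopy class in $S^2\setminus K$ of an oriented simple closed curve with points of $K$ on both sides. Then $G$ has a fixed point.*

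*Proof.* Let $D$ be the disc on the left of the curve. Each element of $G$ is isotopic rel $K$ to a map preserving $D$. Lift $D$ to the universal cover of the component of $S^2\setminus(K\setminus D)$ containing it. Each element has a lift preserving the resulting copy of $K\cap D$. Apply Theorem B. ∎

For any group, the pairs $(x,y)$ with $\{x,y\}$ invariant form a compact set. So it suffices to prove Theorem A for finitely generated nilpotent $G$.

**Step 1: there is a finite orbit.** We use induction on the Hirsch length. Passing to a finite index subgroup, assume $G$ is torsion-free. If it is cyclic, use the Lefschetz theorem.

Otherwise take $H_1,H_2$ as in §6. By induction they have finite index subgroups $J_1,J_2$ with fixed points, and we may take these normal in $G$. Since $J_1J_2$ has finite index, we may assume $\operatorname{Fix}(J_1)\cap\operatorname{Fix}(J_2)=\emptyset$.

Choose a $J_2$-minimal set $K\subset\operatorname{Fix}(J_1)$, an element $g\in J_1\setminus H_2$, and a $g$-recurrent point $z\in\operatorname{Fix}(J_2)$. Let $U$ be the component of $S^2\setminus K$ containing $z$. Lift $J_2$ to $\tilde U$ so that it fixes a point $\tilde z$ over $z$.

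If $g^Nz$ is close enough to $z$, its lift $\tilde z'$ near $\tilde z$ is also fixed by $J_2$. The lift of $g^N$ sending $\tilde z$ to $\tilde z'$ then normalises the lifted $J_2$. So the finite index subgroup $G^+=J_2\rtimes\langle g^N\rangle$ acts on $\tilde U$.

Let $\Lambda$ be the free group of deck transformations commuting with the lifted $J_2$. It is normalised by $G^+$.

*If $\Lambda$ is trivial,* the fixed set of $J_2$ in $\tilde U$ projects homeomorphically onto a clopen subset of the compact set $\operatorname{Fix}(J_2)$. It is therefore compact and $G^+$-invariant, and Theorem B gives a fixed point of $G^+$.

*If $\Lambda$ is infinite cyclic,* a subgroup of index at most two in $G^+$ preserves the free homotopy class of its generator. Either this class is a power of a simple curve, or by (F6) the subgroup permutes the boundary curves of the subsurface it fills. In both cases Lemma 8.1 applies to a finite index subgroup.

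*Finally, $\Lambda$ cannot be non-abelian.* If it were, it would contain two hyperbolic elements with crossing axes. Let $\Sigma$ be the connected subsurface filled by their closed geodesics. By (F6), each $a\in J_2$ is isotopic in $U$ to a map that has finite order on $\Sigma$, and so is an isometry of some hyperbolic metric on $\Sigma$.

A lift of this isometry commutes with both hyperbolic elements, so it is the identity. Hence $a$ preserves the part of $K$ in each complementary disc of $\Sigma$. There are at least two such discs and each meets $K$. This contradicts minimality.

**Step 2: there is an orbit with at most two points.** This step follows [R1]. Let $O$ be a finite orbit with at least three points. Choose a disc system for $O$, invariant up to isotopy, with the least number $q\ge2$ of discs. If $q=2$, apply Lemma 8.1 to a subgroup of index two.

Suppose $q\ge3$. If the collapsed sphere had an invariant multicurve, $G$ would fix a vertex or an edge of its dual tree. Since $G$ is transitive on the marked points, this would give an invariant system with fewer discs. So (F7) applies.

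The group $\Theta$ is cyclic or has a central element with exactly two fixed points. So a subgroup $\Theta'$ of index at most two fixes a point $p$. Since $q\ge3$, the point $p$ is unmarked and $\Theta'$ is non-trivial. By (F7) and Lemma 5.1(a), the preimage of $\Theta'$ in $G$ has a fixed point. Its $G$-orbit has at most two points. ∎

## 9. Proof of Theorem C

By compactness we may assume that $G$ is finitely generated and nilpotent. An action on the disc extends radially to the plane, and a fixed point outside the disc gives one on the boundary. So Theorem B settles the orientation-preserving case.

Now let the orientation-preserving subgroup $H_1$ have index two. We use induction on the Hirsch length and assume the action is faithful. If $H_1$ has torsion, it contains a non-trivial finite order element central in $G$, whose unique fixed point is global. So assume that the torsion subgroup $T$ of $G$ has order at most two.

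Suppose $G/T$ is cyclic. By (F1), $\operatorname{Fix}(T)$ is the disc or an arc. A generator of $G/T$ has a fixed point in it, by Brouwer's fixed point theorem.

Otherwise $G$ maps onto $\mathbb Z^2$. Choose a surjection $G\to\mathbb Z$ whose reduction modulo $2$ is not the orientation character. Its kernel $H_2$ contains an orientation-reversing element $r$, so $G=H_1H_2$. Suppose there is no global fixed point. We repeat Steps 2 and 3 of §6 with closed discs $Y_i$, starting from the given disc $Y_0$.

By induction, $N_i=\operatorname{Fix}(H_2)\subset Y_i$ is non-empty. A $G$-minimal set $L\subset N_i$ is a cyclic minimal set for $H_1$. In the radial extension, Lemma 5.1(b) gives a point $x\in\operatorname{Fix}(H_1)$ linked with $L$.

The point $x$ is interior to $Y_i$. Otherwise the outward ray from $x$ would be pointwise fixed by $H_1$, and $x$ would be unlinked by Lemma 3.1(a),(b). Let $K_i=\{x,rx\}$, which is a two-point orbit of $G$.

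An isotopy class of homeomorphisms of $Y_i\setminus K_i$, with the boundary free to move, is determined by its orientation and its permutation of $K_i$. So $H_1$ is isotopically trivial, and every other element is isotopic to a reflection $s$ exchanging the two punctures.

Choose an $s$-invariant hyperbolic metric with geodesic boundary and two cusps. Let $\tilde s$ be the reflection of the universal cover in a lift of the compact arc $\operatorname{Fix}(s)$. Lifting the isotopies from the identity and from $\tilde s$ gives an action of $G$ on the universal cover.

Adding the limit set compactifies this cover to a closed disc $Y_{i+1}$, and the action extends by the Nielsen extension. On the limit set $r$ acts as $\tilde s$, hence without fixed points. So $\operatorname{Fix}(r)$ and $N_{i+1}$ are compact subsets of the cover itself, and $G$ has no fixed point in $Y_{i+1}$.

As in Step 2 of §6, with $r$ in place of $f$, the projection $N_{i+1}\to N_i$ is injective and misses $L$. Every $K_i$ is interior and projects into $\operatorname{Fix}(H_1)\subset Y_0$. So Step 3 of §6 applies, with balls taken relative to $Y_0$, and gives the same contradiction. ∎
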